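\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\Spin}{\on{Spin}}
\newcommand{\GL}{\on{GL}}
\newcommand{\SL}{\on{SL}}
\newcommand{\SO}{\on{SO}}
\newcommand{\SB}{\on{SB}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\End}{\on{End}}
\newcommand{\cores}{\on{cor}}
\newcommand{\re}{\on{Re}}
\newcommand{\im}{\on{Im}}
\newcommand{\G}{\mathbb G}
\newcommand{\bbP}{\mathbb P}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\pff}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[The Noether Problem for spinor groups]{The Noether Problem for split and non-split spinor groups of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

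\subjclass[2020]{Primary 14E08, 14M20, 11E72}
\keywords{Noether Problem, rationality, spinor groups, algebras with involution}

\begin{abstract}
Over any field of characteristic $\neq 2$, we prove that $B\Spin_n$ is stably rational for $n\leq 16$. The same holds for the quasi-split forms of $\Spin_{14}$, and for the spinor groups of quadratic forms of small dimension and small Clifford index. It fails for a non-split form of $\Spin_7$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a linear algebraic group over a field $k$, and let $V$ be a generically free representation of $G$. Up to the adjunction of indeterminates, the field $k(V)^G$ does not depend on $V$. One calls $BG$ stably rational, or retract rational, if this field is so over $k$. In this paper the Noether Problem is the question of whether $BG$ has these properties.

For the split group $\Spin_n$, Kordonski{\u\i}~\cite{Ko} proved stable rationality over $\mathbb C$ when $n=7$ or $10$. Colliot-Th\'el\`ene and Sansuc~\cite{CTS} obtained retract rationality for $n\leq 12$ in characteristic $0$, and Merkurjev~\cite{Me19} for $n\leq14$ in characteristic $\neq2$. The closest predecessor of our work is the theorem of Reichstein and Scavia~\cite{RS}: over any field of characteristic $\neq 2$, $B\Spin_n$ is stably rational for $n\leq 14$. Their proof uses dense orbits in projectivized spin representations. No such orbits exist for $n\geq15$, and Merkurjev~\cite[Conjecture 4.5]{Me17} conjectured that retract rationality fails in that range.

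We enlarge the range of $n$, and we allow the group to be non-split. Let $q$ be a non-degenerate quadratic form of dimension $n\geq3$ over $k$. Let $S$ be a simple module over the even Clifford algebra $C_0(q)$, and let $\Delta$ be the division algebra of its endomorphisms.

\begin{thm}\label{mainthm}
Assume that $\on{char}(k)\neq 2$. Then $B\Spin(q)$ is stably rational over $k$ in each of the following cases:

\smallskip
(a) $\dim_k S\leq 128$ and $\Delta$ is commutative;

(b) $\dim_k S\leq 64$ and $\dim_k\Delta\leq 16$.

\smallskip\noindent
In particular, $B\Spin_n$ is stably rational over $k$ for all $n\leq16$.
\end{thm}

In terms of $n$ and the index of $\Delta$, the theorem covers the following cases.
\[
\begin{array}{l|ccc}
 & \text{index }1&\text{index }2&\text{index }4\\ \hline
n\text{ odd, or trivial discriminant} & n\leq16&n\leq 12&n\leq10\\
n\text{ even, non-trivial discriminant} & n\leq14&n\leq10&
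\end{array}
\]
The theorem of~\cite{RS} is the split case of (b), and our argument gives a new proof of it. Part (a) shows that Merkurjev's conjecture fails for $n=15$ and $16$ over every field of characteristic $\neq 2$. The bound on $\Delta$ in (b) cannot be omitted.

\begin{thm}\label{negative}
There exist a field $k$ of characteristic $\neq2$ and a $7$-dimensional form $q$ over $k$, with $\dim_kS=\dim_k\Delta=64$, such that $B\Spin(q)$ is not retract rational over $k$.
\end{thm}

We do not settle the Noether Problem for $\Spin_n$ with $n\geq17$. Our method depends on the groups $E_6$ and $E_7$, and we see no way of extending it to that range.

The plan is as follows. In Section~\ref{prelim} we restate the problem in terms of decompositions of algebras into quaternion factors; for split groups this reduction goes back to~\cite{Me19}. In degree $8$ these decompositions are parametrized by open subsets of flag varieties of types $E_6$ and $E_7$ (Section~\ref{sect.frames}). This is the algebraic Iwasawa decomposition, combined with a description of the finite group $M$ that is familiar from the theory of split real groups; cf.~\cite{ABPTV}. The relation between $E_6$ and decomposability of symplectic involutions appears in~\cite{GPT}. In Section~\ref{sect.d4} we use the flag varieties to move a decomposition into good position with respect to a quartic subalgebra. Theorems~\ref{mainthm}(b) and~\ref{negative} are proved in Section~\ref{sect.nonsplit}. After some preparation in Section~\ref{sect.quartic}, we treat the quasi-split forms of $\Spin_{14}$ in Section~\ref{sect.14}. The case of $\Spin_{15}$ and $\Spin_{16}$ follows by letting the discriminant vary.

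\section{Preliminaries on the Noether Problem}\label{prelim}

From now on $\on{char}(k)\neq2$, $F$ denotes a field containing $k$, and $F_s$ is a separable closure of $F$. Our references for quadratic forms and involutions are~\cite{EKM} and~\cite{KMRT}. We write $\pff a=\ang{1,-a}$, $c(q)$ for the Clifford invariant, and $Q^0$ for the space of pure quaternions in $Q$. Recall that the Clifford and Arason invariants have kernels $I^3$ and $I^4$, that a form in $I^r$ of dimension $<2^r$ is hyperbolic, and that a $10$-dimensional form in $I^3$ is isotropic.

All our stacks have the form $[X/\GL_N]$, where $X$ is a geometrically integral variety. The resulting object over $k(X)$ is called the \emph{generic object}. The stable birational class of $X$ depends only on the stack, and we write $\sim$ for stable birational equivalence. We describe a stack by listing its objects over $F$, and we pass to dense open substacks without comment. Two rules will be used constantly.

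\smallskip
(R1) If two stacks dominate a third, and their fibers over its generic object are stably birational, then they are stably birational. So we may add or forget data ranging over a stably rational variety or stack. Examples are a vector in a vector bundle, a point of a torsor under the unit group of a separable algebra, an object of a neutral $\mu_2$-gerbe, and a decomposition of a quadratic space into orthogonal lines.

\smallskip
(R2) A projective homogeneous variety with a rational point is rational~\cite{BT}. Hence two such varieties are stably birational if they have points over the same field extensions.

\smallskip
For a Brauer class $\beta$, let $\SB(\beta)$ be any Severi--Brauer variety of class $\beta$. A $\mu_2$-gerbe or $\G_m$-gerbe of class $\beta$ is stably birational to $\SB(\beta)$. So is the variety of isomorphisms between two algebras of the same degree whose classes differ by $\beta$. Weil restriction along a finite separable extension preserves $\sim$.

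A \emph{frame} of a central simple $F$-algebra $D$ of degree $2^m$ is a sequence of lines $Fu_1,Fv_1,\dots,Fu_m,Fv_m$ such that $u_i^2,v_i^2\in F^\times$, $u_iv_i=-v_iu_i$, and generators with different indices commute. Framed algebras are the objects of $B\Gamma_m$, where $\Gamma_m=\mu_2^{2m}$. For $\beta\in\on{Br}(k)$, let $X_m(\beta)$ be the total space of the family
\[ \SB\big(\beta+(a_1,b_1)+\dots+(a_m,b_m)\big),\qquad (a_1,b_1,\dots,a_m,b_m)\in\G_m^{2m}. \]

\begin{lemma}\label{reduction}
Let $m=\lfloor (n-1)/2\rfloor$. If $n$ is odd or $q$ has trivial discriminant, then $B\Spin(q)\sim X_m(c(q))$. If $n$ is even and $q$ has discriminant $d$, then $B\Spin(q)$ is stably birational to the total space of the family $X_m(c(q)+(d,t))$, $t\in\G_m$.
\end{lemma}

\begin{proof}
The fiber of $B\Spin(q)\to B\SO(q)$ over a form $q'$ is a $\mu_2$-gerbe of class $c(q')+c(q)$. By (R1) we may equip $q'$ with an orthogonal basis. If $n$ is odd, suitable even monomials in the basis form a frame of $C_0(q')$. This identifies the diagonal subgroup of $\SO(q)$ with $\Gamma_m$, and the lemma follows. If $n$ is even, write $q'=t(q''\perp\ang1)$, where $t$ is arbitrary and $q''$ is a diagonal form of dimension $2m+1$ and fixed determinant. Then $c(q')=c(q'')+(d,t)$, and we conclude as before.
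\end{proof}

\begin{lemma}\label{weil}
Let $\beta\in\on{Br}(F)$ and let $Z=F(\sqrt d)$ be a quadratic extension. Then $R_{Z/F}\SB(\beta_Z)$ is stably birational to the total space of the family $\SB(\beta+(d,t))$, $t\in\G_m$.
\end{lemma}

\begin{proof}
Over the function field of the second variety $\beta_Z=0$, so the first becomes rational. Over the function field of the first, $\beta=(d,t_0)$ for some $t_0$. The second then becomes stably birational to the rational variety $tt_0=x^2-dy^2$.
\end{proof}

\section{Frames and exceptional groups}\label{sect.frames}

A framed algebra $D$ carries the involution $\omega$ for which all $u_i,v_i$ are skew. It is symplectic when $m=3$. A frame of an algebra with involution $(\mc A,\tau)$ is required to consist of $F$-lines of skew elements. We allow $\tau$ to be unitary, with center a quadratic \'etale $F$-algebra $Z$. A frame then identifies $(\mc A,\tau)$ with $(D\otimes Z,\omega\otimes\iota)$, where $D$ is framed and $\iota$ is the conjugation of $Z$.

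Let $G$ be a split adjoint group of type $E_6$ or $E_7$ over $F$, with a split maximal torus $T$ and a Borel subgroup $P_0\supset T$. Let $\theta$ be an involution of $G$ acting on $T$ by inversion. Set $K=(G^\theta)^\circ$ and $M=K\cap T$, and let $\mf g=\mf k\oplus\mf p$ be the eigenspace decomposition. By the classification of involutions~\cite{Sp}, over $F_s$ we have
\[ K=\on{PSp}_8,\ \ \mf p=\textstyle\bigwedge^4_0 \quad (\text{type }E_6),\qquad K=\SL_8/\mu_4,\ \ \mf p=\bigwedge^4\quad(\text{type }E_7). \]
Thus $K$ determines an algebra with involution $(\mc A,\tau)$ of degree $8$, symplectic or unitary respectively, and $\mf k$ is the space of its skew elements of trace $0$. Moreover $\mf k$ is the direct sum of the lines $\mf k_\alpha=(\mf g_\alpha\oplus\mf g_{-\alpha})^\theta$, $\alpha>0$.

Fix roots $\alpha_i,\beta_i$ ($i=1,2,3$) of $E_6\subset E_7$, with $\ang{\alpha_i,\beta_i}=1$, which span three orthogonal subsystems of type $A_2$.

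\begin{lemma}\label{iwasawa}
(a) The lines $\mf k_{\alpha_i},\mf k_{\beta_i}$ form a frame of $(\mc A,\tau)$, and $M$ maps isomorphically onto the group $\Gamma_3$ of inner automorphisms preserving it.

(b) Every framed symplectic or unitary algebra of degree $8$ over $F$ arises in this way from a suitable $\theta$.

(c) The map $K/M\to G/P_0$ is an open immersion.
\end{lemma}

\begin{proof}
(a) We may work over $F_s$. Let $G_\alpha$ be the semisimple subgroup of rank $1$ attached to $\alpha$, and let $K_\alpha=(G_\alpha^\theta)^\circ$. This torus has Lie algebra $\mf k_\alpha$, and is the image of a cocharacter conjugate in $G_\alpha$ to $\alpha^\vee$. The highest weight of this cocharacter on $\mf g$ is $2$, and its weight space is a line in $\mf p$. Write the cocharacter as $(c_1\geq\dots\geq c_8)$, with $\sum c_i=0$. Looking at $\mf p$ and at $\mf k$ gives $c_1+\dots+c_4=2$ and $c_1-c_8\leq1$. Hence $c_1=\dots=c_4=\frac12$ and $c_5=\dots=c_8=-\frac12$.

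It follows that a generator $e_\alpha$ of $\mf k_\alpha$ has non-zero scalar square, and that $\alpha^\vee(-1)\in K_\alpha$ is conjugation by $e_\alpha$. Therefore $e_\alpha e_\beta=(-1)^{\ang{\alpha,\beta}}e_\beta e_\alpha$, and we obtain a frame. The group $T[2]$ acts faithfully on $\mf k$ and preserves the frame. Its subgroup $M$ acts by inner automorphisms and contains all $\alpha^\vee(-1)$, so $M\simeq\Gamma_3$.

(b) The full automorphism group of the framed algebra has order $2^6$, respectively $2^7$, so it equals $T[2]$. Twisting by a $T[2]$-torsor does not change $(G,T,P_0)$, because $T$ is split.

(c) The Borel subgroups $P_0$ and $\theta(P_0)$ are opposite. Hence $K\cap P_0=M$ scheme-theoretically, and $\dim K=\dim G/P_0$.
\end{proof}

\section{Subgroups of type $D_4$}\label{sect.d4}

Let $H\subset G$ be generated by the root groups of a subsystem $D_4\subset E_6$ containing $\alpha_1$ and $\beta_1$. Let $V_1,V_2,V_3$ be its three $8$-dimensional representations. Isotropic lines in $V_i$ and $V_j$ are \emph{incident} if their triality product vanishes. We need two types of parabolic subgroups of $H$. Type $P_2$ is the stabilizer of an isotropic plane in $V_1$, or equivalently of the highest root space. Type $P_{134}$ is the stabilizer of three pairwise incident lines in $V_1,V_2,V_3$, or equivalently of the sum of the two highest root spaces.

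\begin{lemma}\label{isotropy}
Let $F$ be infinite, and let $H'$ be an $F$-subgroup of the split group $G$ which is conjugate to $H$ over $F_s$. Assume that the Galois action attached to $H'$ permutes $V_1,V_2,V_3$ transitively. Then $H'$ has a parabolic $F$-subgroup of type $P_{134}$ if $G$ is of type $E_6$, and of type $P_2$ if $G$ is of type $E_7$.
\end{lemma}

\begin{proof}
Let $V$ be a minuscule representation of the simply connected cover of $G$. Call a vector \emph{extremal} if it is conjugate to a weight vector, and a \emph{root element} of $\mf g$ one that is conjugate to a root vector. Write $V=W\oplus W'$, where $W=V^{H'}$ and $W'$ is the $H'$-stable complement.

\smallskip
\emph{Type $E_6$.} Here $\dim W=3$. Since $G$ is split, $V$ contains a $6$-dimensional $F$-subspace whose non-zero vectors are extremal. So there is an extremal $F$-vector $\eta\in W'$. Over $F_s$, identify $V$ with the Albert algebra so that $W$ is the diagonal. Then $\eta=(\eta_1,\eta_2,\eta_3)\in V_1\oplus V_2\oplus V_3$, and each $\eta_i$ is non-zero by transitivity. The equation $\eta^\#=0$ says that the $\eta_i$ are isotropic and pairwise incident. The stabilizer of the three lines they span is the required parabolic subgroup.

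\smallskip
\emph{Type $E_7$.} The centralizer of $H'$ has type $A_1^3$. Let $\mf a$ be its Lie algebra and $U_1,U_2,U_3$ its $2$-dimensional representations. Over $F_s$,
\begin{gather*}
W=U_1\otimes U_2\otimes U_3,\qquad W'=\bigoplus_i V_i\otimes U_i,\\
\mf g=\mf h'\oplus\mf a\oplus\bigoplus_l V_l\otimes U_i\otimes U_j\qquad(\{i,j,l\}=\{1,2,3\}).
\end{gather*}
The spaces $W$ and $W'$ are orthogonal for the symplectic form $\ang{\ ,\ }$ on $V$. For $X\in\mf g$ and $w\in W$, the $W$-component of $Xw$ is $X_{\mf a}w$. Once again we look for an extremal $F$-vector in $W'$.

Every $F$-vector $\xi\neq0$ of $V$ is killed by a $3$-dimensional $F$-space of root elements. We see this by the usual reduction (cf.~\cite{Kru}). Consider the grading $56=1+27+27+1$. After a translation we may assume that the first component of $\xi$ is non-zero, and then, using the unipotent radical, that the second is zero. It remains to treat a vector in the $27$-dimensional representation of split $E_6$. The grading $27=1+16+10$ reduces this in the same way to a vector in the split $10$-dimensional quadratic space. Such a vector is killed by a split $\mf{so}_8$, which contains a space of the required kind.

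Choose $\xi\in W$ in general position, so that its stabilizer in $\mf a$ has dimension $2$. If $X\xi=0$, then $X_{\mf a}\xi=0$. Our $3$-dimensional space therefore contains a root element $X$ with $X_{\mf a}=0$, and then $XW\subset W'$. If $XW=0$, then $XV\subset W^\perp=W'$, and $XV$ contains extremal $F$-vectors. Otherwise take $w\in W$ with $Xw\neq0$. In the decomposition $56=(2\otimes12)\oplus32$ attached to $X$, we have $Xw=e\otimes y$, and the norm of $y$ is a non-zero multiple of $\ang{w,Xw}=0$. So $Xw$ is extremal. In both cases we have found an extremal $F$-vector $\eta=(\eta_1,\eta_2,\eta_3)\in W'$.

Let $I_i\subset V_i$ be the image of $\eta_i\colon U_i^*\to V_i$. By transitivity these spaces have the same dimension, $1$ or $2$. As $\eta$ is extremal, $\ang{\eta,Y\eta}=0$ for all $Y\in\mf g$. For $Y\in\mf a$ this says that the $I_i$ are totally isotropic. For $Y\in V_l\otimes U_i\otimes U_j$ it says that the triality product of $I_i$ and $I_j$ vanishes. Hence the stabilizer of $(I_1,I_2,I_3)$ is a parabolic $F$-subgroup of $H'$. It has type $P_2$ if $\dim I_i=2$, and type $P_{134}$ if $\dim I_i=1$. In the second case it determines an $F$-plane of root elements in $\mf h'$, and the stabilizer of an $F$-line in this plane has type $P_2$.
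\end{proof}

Now let $(\mc A,\tau)$ be any symplectic or unitary algebra of degree $8$ over $F$. Let $L\subset\Sym(\mc A,\tau)$ be a quartic \'etale $F$-algebra whose centralizer is a quaternion algebra over $L$, respectively over $L\otimes Z$. In the symplectic case, call a frame \emph{adapted} to $L$ if $u_1$ and $v_1$ are pure quaternions in this centralizer. In the unitary case we require this of $u_1$ only.

\begin{prop}\label{moving}
If $L$ is a field whose Galois closure has group $\on{S}_4$, then the variety of frames of $(\mc A,\tau)$ is stably birational to the variety of frames adapted to $L$.
\end{prop}

\begin{proof}
By Lemma~\ref{iwasawa}(b), we can choose $\theta$ so that $(\mc A,\tau)$ is given by a torsor $\mc T$ under the adjoint quotient of $K$. The variety of frames is $\mc T/M$, and it maps to the gerbe $[\mc T/K]$. By (R1) it suffices to compare fibers over the generic object of this gerbe. So, after a regular extension of $F$, we are given a $K$-torsor lifting $\mc T$, and we must compare the twist of $K/M$ with its subvariety of adapted frames.

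We first describe this subvariety over $F_s$. The group $J=(H^\theta)^\circ$ has type $A_1^4$ and lies in the symplectic group, so it is the image of a block-diagonal $\SL_2^4$. We may thus assume that $\on{Lie}(J)$ is the space of pure quaternions in the centralizer of $L$. Put $\mf n=\mf g_{\alpha_1}\oplus\mf g_{\beta_1}$ in type $E_6$, and $\mf n=\mf g_{\alpha_1}$ in type $E_7$. Choose $P_0$ so that it stabilizes $\mf n$. The stabilizer of $\mf n$ in $H$ has type $P_{134}$, respectively $P_2$. Let
\[ \mc B=G/P_0,\qquad \mc B_H=\{gP_0 : g\mf n\in H\cdot\mf n\}. \]
We claim that the adapted frames form the open subset $\mc B_H\cap K/M$ of $\mc B_H$.

Let $g\in K$. If $g\mf n\subset\mf h$, then projecting to $\mf k$ shows that $gM$ is adapted. Conversely, suppose that $gM$ is adapted. By Skolem--Noether, after multiplying $g$ by an element of $J$ we may assume that it preserves $\mf k_{\alpha_1}$, and in type $E_6$ also $\mf k_{\beta_1}$. Now $\mf k_\alpha$ determines the torus $K_\alpha$, and $K_\alpha$ determines $G_\alpha$ through its extreme weight spaces. In type $E_7$, therefore, $g$ normalizes $G_{\alpha_1}\subset H$, and $g\mf n\in H\cdot\mf n$. In type $E_6$, $g$ normalizes the subgroup of $H$ of type $A_2$ generated by $G_{\alpha_1}$ and $G_{\beta_1}$. So $g\mf n$ is $H$-conjugate to $\mf n$ or to $\theta\mf n$. These two are $H$-conjugate, since $-1$ lies in the Weyl group of $D_4$. This proves the claim.

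The groups $J$ and $H$ have the same invariants in $\mf g$, hence the same connected centralizer, and $H$ is the derived group of the connected centralizer of the latter. Thus $J$ determines $H$, and $L$ determines an $F$-subgroup $H'$ of the twisted group $G'$. The restrictions of $V_1,V_2,V_3$ to $J$ correspond to the three ways of dividing its four factors into pairs. So the Galois group permutes them transitively, and continues to do so over regular extensions of $F$.

Let $\mc B'\supset\mc B'_H$ be the twisted varieties. Over $F(\mc B'_H)$ the variety $\mc B'$ has a point, so it is rational. Over $F(\mc B')$ the group $G'$ is split, so the twist of $H\cdot\mf n$ is rational by Lemma~\ref{isotropy} and (R2). The generic fiber of $\mc B'_H$ over this twist is the variety of Borel subgroups of a parabolic subgroup of a split group, which is also rational. Hence $\mc B'\sim\mc B'_H$.
\end{proof}

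\section{The Noether Problem for non-split spinor groups}\label{sect.nonsplit}

\begin{lemma}\label{rost}
Let $D$ be a framed algebra of degree $8$ over $F$. There are a homogeneous space $Y\sim X_3([D])$ of $\GL_1(D)$ and a morphism $Y\to\G_m$, induced by the reduced norm, with the following property. Over any extension of $F$, the fiber over $\lambda$ is a dense open subset of a projective homogeneous variety, and the latter has a rational point if and only if $(\lambda)\cup[D]=0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{iwasawa}(b) to the unitary algebra $D\times D^{\rm op}$, so that $G$ has type $E_7$ and $K=\SL_1(D)/\mu_4$. Let $M'\subset\SL_1(D)$ be the preimage of $M$, and put $Y=\GL_1(D)/M'$. This is a $\G_m$-torsor over the variety $\on{PGL}_1(D)/\Gamma_3$ of frames of $D$. The latter classifies framed algebras with an isomorphism to $D$, so it is stably birational to $X_3([D])$.

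The fiber of $Y$ over $\lambda$ is the twist of $K/M$ by the $\SL_1(D)$-torsor $\on{Nrd}=\lambda$. It is open in the twist of $G/P_0$, which has a point exactly when the induced torsor under the simply connected split group $E_7$ is trivial. By Garibaldi's theorem~\cite{Ga}, the Rost invariant of this group has trivial kernel. The map $\SL_1(D)\to E_7$ has Rost multiplier $1$, its image being a subsystem subgroup. Finally, the Rost invariant of $\SL_1(D)$ generates the same group of invariants as $\lambda\mapsto(\lambda)\cup[D]$; see~\cite{GMS}.
\end{proof}

\begin{prop}\label{small}
Let $\beta\in\on{Br}(k)$ satisfy $2\beta=0$ and have index $2^r$, where $r\leq2$. If $r\leq m\leq 6-r$, then $X_m(\beta)$ is stably rational.
\end{prop}

\begin{proof}
If $m>4$, adjoin the last $m-4$ pairs $a_i,b_i$ to $k$ and add the corresponding symbols to $\beta$. The index stays at most $4$, so we may assume that $m\leq4$. By Albert's theorem $\beta$ is the class of a biquaternion algebra $A$. Let $\phi$ be an Albert form of $A$.

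The case $m=0$ is trivial. For $m=1$ and $2$, Lemma~\ref{reduction} identifies $X_m(\beta)$ with $B\SL_1(Q)$ and $B\on{Sp}(A,\sigma)$, where $[Q]=\beta$ and $\sigma$ is symplectic. These are stably birational to $\GL_1(Q)/\SL_1(Q)=\G_m$ and to $\GL_1(A)/\on{Sp}(A,\sigma)$, which is open in $\Sym(A,\sigma)$.

Let $m=3$. We have $(\lambda)\cup\beta=0$ if and only if the $12$-dimensional form $\pff\lambda\otimes\phi$ is hyperbolic. By Lemma~\ref{rost} and (R2), $X_3(\beta)$ is stably birational to the variety of pairs consisting of $\lambda$ and a Lagrangian of this form in a given family. Taking graphs, this variety is birational to the group of proper similitudes of $\phi$. That group is $(\GL_1(A)\times\G_m)/\G_m$, so it is stably rational.

Let $m=4$. Apply Lemma~\ref{rost} to $A\otimes(a,b)$ over $k(a,b)$. It shows that $X_4(\beta)$ is stably birational to the total space of a projective homogeneous variety $\mc B$ over $k(\lambda,a,b)$, which has a point over an extension exactly when
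\begin{equation}\label{e.symbol}
(\lambda)\cup\beta=(\lambda)\cup(a)\cup(b).
\end{equation}
We compare $\mc B$ with a tower of three quadrics.

Let $F_1$ be the function field of $\rho_1=\pff\lambda\otimes\phi$ over $k(\lambda)$. Over $F_1$, the form $\rho_1\in I^3$ is isotropic, hence Witt equivalent to a scalar multiple of a $3$-fold Pfister form $\pi$. Since $\sqrt\lambda$ splits $\pi$, we can write $\pi=\pff\lambda\perp\rho_2$. Let $F_2$ be the function field of the affine quadric $\rho_2=-a$ over $F_1(a)$. Over $F_2$ we have $\pi=\pff{\lambda,a}\perp\rho_3$. Let $F_3$ be the function field of $\rho_3=-b$ over $F_2(b)$. The three equations can be solved for $\lambda$, $a$ and $b$, so $F_3$ is rational over $k$. Over $F_3$ we have $\pi=\pff{\lambda,a,b}$, so \eqref{e.symbol} holds and $\mc B$ is rational.

Conversely, suppose that \eqref{e.symbol} holds. Then $\rho_1$ becomes hyperbolic over the function field of $\pff{\lambda,a,b}$. The dimension of its anisotropic part is therefore divisible by $8$, and $\rho_1$ is isotropic. Over its function field $\pi\simeq\pff{\lambda,a,b}$, so by Witt cancellation the other two quadrics have points in turn. Thus the tower is rational over the function field of $\mc B$, and $X_4(\beta)$ is stably rational.
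\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}(b)]
Let $2^r$ be the index of $\Delta$, and let $m$ be as in Lemma~\ref{reduction}; then $r\leq m$. If $n$ is odd or the discriminant is trivial, then $\dim_kS=2^{m+r}$ and $\dim_k\Delta=4^r$, and Proposition~\ref{small} applies to $c(q)$. Otherwise $\dim_kS=2^{m+r+1}$ and $\dim_k\Delta=2\cdot4^r$, so $r\leq1$. The class $c(q)+(d,t)$ has index at most $2^{r+1}$, and Proposition~\ref{small} applies over $k(t)$ unless $m=r=1$. In that case $\Spin(q)=R_{Z/k}\SL_1(\Delta)$, where $Z=k(\sqrt d)$, and $B\Spin(q)\sim R_{Z/k}\G_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{negative}]
By~\cite[\S2]{Me95} (see also~\cite[\S6]{HW}), there exist a field $k$ of characteristic $\neq 2$, a division algebra $D$ which is a product of three quaternion algebras, and $\lambda_0\in k^\times$, such that
\[ (\lambda_0)\cup[D]=0,\qquad \lambda_0\notin k^{\times2}\on{Nrd}(D^\times). \]
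Choose $q$ of dimension $7$ with $C_0(q)\simeq D$. Then $B\Spin(q)\sim Y$, with $Y$ as in Lemma~\ref{rost}.

Suppose that a dense open subset $U\subset Y$ is a retract of an open subset of an affine space. The fibers of $Y$ over $1$ and $\lambda_0$ have $k$-points. Translate these points into $U$ by elements of $D^\times$, and join them by a line in the affine space. We obtain $\lambda(t)\in k(t)^\times$, invertible at $0$ and $1$, such that $(\lambda(t))\cup[D]=0$ and $\lambda(1)/\lambda(0)\in\lambda_0\on{Nrd}(D^\times)$.

Let $p$ be a monic irreducible polynomial occurring in $\lambda(t)$ with odd exponent. Taking residues shows that $k[t]/(p)$ splits $D$. So $p(0)$ and $p(1)$, being norms from this field, are reduced norms. Hence $\lambda(1)/\lambda(0)\in k^{\times2}\on{Nrd}(D^\times)$, a contradiction.
\end{proof}

\section{Quartic subalgebras}\label{sect.quartic}

Let $L$ be a quartic \'etale $F$-algebra and $C$ its cubic resolvent. The sextic algebra corresponding to unordered pairs of points of $\on{Spec}L$ has the form $C(\sqrt\delta)$, where $N_{C/F}(\delta)$ is a square. Fix a non-degenerate linear form $f\colon C\to F$. For $d\in F^\times$ and $w\in C^\times$, consider the $6$-dimensional form
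\[ \psi_{d,w}=f_*\big(\ang w\otimes\pff{d\delta}\big). \]

\begin{lemma}\label{tori}
(a) Consider the stack of $6$-dimensional forms $\psi$, equipped with an identification of the center of $C_0(\psi)$ with $F[x]/(x^2-d)$ and an embedding of $L$ in the symmetric elements of $C_0(\psi)$. The rule $w\mapsto\psi_{d,w}$ makes $R_{C/F}\G_m$ a torsor over this stack, under the unit group of $C(\sqrt{d\delta})$.

(b) One can choose $f$ so that $c(\psi_{1,w})=\cores_{C/F}(\delta,w)$ for all $w$.

(c) With this choice, $R_{C/F}\G_m$ maps with stably rational fibers to the stack of framed algebras $A$ of degree $4$ with an embedding $L\to\Sym(A,\omega)$. The algebra attached to $b\in C^\times$ has class $\cores_{C/F}(\delta,b)$.
\end{lemma}

\begin{proof}
(a) Over $F_s$, $\psi_{d,w}$ is an orthogonal sum of three planes. Their volume elements $\zeta_i$ commute and can be normalized so that $\zeta_i^2=d\delta_i$. The product $\zeta_1\zeta_2\zeta_3$ generates the center of $C_0$, and $1$ and the $\zeta_i\zeta_j$ span a symmetric subalgebra that descends to $L$. So $\psi_{d,w}$ is an object of the stack. By the isomorphism $A_3=D_3$ \cite[\S15.D]{KMRT}, all objects are isomorphic over $F_s$, and their automorphism group is a maximal torus of $\SO(\psi)$. This torus is the kernel of the norm from $C(\sqrt{d\delta})$ to $C$, and twisting by the torsor defined by $w$ turns $\psi_{d,1}$ into $\psi_{d,w}$. This proves (a).

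(b) For $d=1$, an object is an Albert form with an embedding of $L$ in the associated biquaternion algebra. Since $L\subset\End_F(L)$, some $\psi_{1,w}$ is hyperbolic. Absorb this $w$ into $f$. Then each $\psi_{1,w}$ is Witt equivalent to $-f_*\pff{\delta,w}$.

(c) By (R1) we may replace the frame by the decomposition $A=Q_1\otimes Q_2$. This amounts to an Albert form, up to similarity, with an orthogonal decomposition into two ternary forms. The isometry equal to $1$ and $-1$ on the two summands induces $g\mapsto\omega(g)^{-1}$ on $\SL_1(A)$. So $L$ is symmetric if and only if this isometry inverts the torus in (a), that is, acts on each of the three planes as a reflection. The stack is therefore that of rank $1$ quadratic forms $\ang b$ over $C$ up to scalars from $F$, namely $B(R_{C/F}\mu_2/\mu_2)$. The Albert form is $\psi_{1,b}$. Since $[C:F]$ is odd, $\mu_2$ is a direct factor of $R_{C/F}\mu_2$, and (c) follows.
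\end{proof}

\begin{lemma}\label{transfer}
Let $C/F$ be a separable cubic field extension and $f\colon C\to F$ a non-zero linear form. Let $\Theta$ be a quaternion algebra over $C$, with norm form $n_\Theta$ and trivial corestriction. Then the variety of pairs $(b,\Lambda)$, where $b\in C^\times$ and $\Lambda$ is a Lagrangian of $\rho=f_*(b\,n_\Theta)$ in a given family, is stably rational.
\end{lemma}

\begin{proof}
The form $\rho$ lies in $I^3$. By~\cite[(43.9)]{KMRT}, a quaternion algebra over $C$ with trivial corestriction has a slot in $F$; write $\Theta=(a,\nu)$ with $a\in F^\times$. Consider the quadric $f(b\,n_\Theta(z_1))=0$ over the generic point $b$, and put $b'=b\,n_\Theta(z_1)$. Over its function field,
\[ \rho\simeq\rho'\perp-\rho'',\qquad \rho'=\pff a\otimes f_*\ang{b'},\quad \rho''=\pff a\otimes f_*\ang{b'\nu}. \]
Here $\rho'$ has Witt index at least $2$, since $f(b')=0$. If $\rho$ is hyperbolic, then $\rho''\simeq\rho'$ is isotropic. If $\rho''$ is isotropic, then the anisotropic part of $\rho$ has dimension at most $6$, so $\rho$ is hyperbolic. By (R2) we may replace $\Lambda$ by $z_1$ and an isotropic vector $z_2\in C(\sqrt a)$ of $\rho''$. In the coordinates $(z_1,z_2,b')$ the equations are $f(b')=f(b'\nu N(z_2))=0$. These are two independent linear equations in $b'\in C$, so they define a rational variety.
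\end{proof}

The next lemma is a birational version of a result on common maximal subfields; compare~\cite{Kra}.

\begin{lemma}\label{pencil}
Let $E/F$ be a quadratic field extension, and let $A$ be a central simple $E$-algebra of degree $4$ whose corestriction has index at most $2$. Then the variety $\mc L$ of quartic \'etale $F$-subalgebras $L\subset A$, such that $L\otimes E\to A$ is injective, is stably rational.
\end{lemma}

\begin{proof}
Write $A\otimes_FF_s=\End(U_1)\times\End(U_2)$. A point of $\mc L$ is an unordered quadruple of pairs of lines $(\ell_i,\ell_i')$ with $U_1=\bigoplus\ell_i$ and $U_2=\bigoplus\ell'_i$. Twist the third factor of $U_1\otimes U_2\otimes F_s^2$ by a quaternion algebra in the class of the corestriction. The product then descends to an $F$-vector space $W$. The subspaces $\bigoplus\ell_i\otimes\ell'_i\otimes F_s^2$ form a vector bundle over $\mc L$. It maps birationally to $W$, because a general pencil of $4\times4$ matrices has a unique diagonalization.
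\end{proof}

\section{The Noether Problem for quasi-split $\Spin_{14}$, and for $\Spin_{15}$ and $\Spin_{16}$}\label{sect.14}

Fix a quadratic field extension $Z=k(\sqrt d)$; we also write $Z$ for $Z\otimes_kF$. Let $\mc X$ be the stack of framed algebras of degree $64$ with a $Z$-point on their Severi--Brauer variety.

\begin{prop}\label{prop.14}
$\mc X$ is stably rational over $k$.
\end{prop}

For a framed algebra $D$, let $*$ denote the involution $\omega\otimes\iota$ of $D_Z$. A symmetric element is written $h=\re h+\sqrt d\,\im h$, where $\re h\in D$ is $\omega$-symmetric and $\im h\in D$ is skew. If $h$ is invertible, put $\tau_h(a)=h^{-1}a^*h$. The proof has four steps.

\subsection*{Step 1: Normalizing a hermitian form}
We show that $\mc X\sim\mc X_1$, where the objects of $\mc X_1$ are
\begin{quote}
a framed algebra $D$ of degree $8$, a skew element $x\in D$, and a frame of $(D_Z,\tau_h)$, where $h=1+\sqrt d\,x$.
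\end{quote}

Let $\phi$ be the split form of dimension $10$. Choose an orthogonal basis $x_0,\dots,x_9$ such that the span of $x_0,x_1,x_2$ and its orthogonal complement are split. Let $\Gamma'=\Gamma_4\times\mu_2$ be the diagonal subgroup of $\SO(\phi)$, let $S_{16}$ be a half-spin representation, and let $\End(U^*)=Q_1\otimes Q_2$ be a split framed algebra of degree $4$. Then
\[ \mc X\sim[\mathbf P/(\Gamma_2\times\Gamma')],\qquad \mathbf P=R_{Z/k}\bbP(U\otimes S_{16}). \]

A vector $y$ defines a symmetric bilinear form $\gamma_y$ on $S_{16}$, and a $3$-vector $y$ defines a skew one. For $[v]\in\mathbf P$, put $h_y=\gamma_y(v,\bar v)$ in the first case and $h_y=\sqrt d\,\gamma_y(v,\bar v)$ in the second. These are hermitian forms on $U^*_Z$, and we view them as symmetric elements of $(Q_1\otimes Q_2)_Z$. So $\re h_y$ lies in a $10$-dimensional space, and $\im h_y\in Q_1^0\oplus Q_2^0$. Define $Y\subset\mathbf P$ by the $9+6+3+3=21$ equations
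\begin{equation}\label{e.slice}
\re h_{x_0}\in k\cdot1,\quad \im h_{x_1}=0,\quad \im h_{x_2}\in Q_1^0,\quad \im h_{x_0\wedge x_1\wedge x_2}\in Q_2^0.
\end{equation}

To interpret them, write $S_{16}=S_2\otimes S_8$ under $\Spin_3\times\Spin_7$, and let $\kappa$ be the invariant symmetric form on $S_8$. Then $v$ is a linear map $(U\otimes S_2)^*_Z\to (S_8)_Z$, and $h=\kappa(v,\bar v)$ is the pull-back of a hermitian form adapted to the frame of $\End(S_8)$. The four forms $\gamma_y$ occurring in \eqref{e.slice} are the products of $\kappa$ with the four bilinear forms on $S_2$ that are eigenvectors for $\Gamma_1$. So the four $h_y$ are the coefficients of $h$ in an eigenbasis $p_0,\dots,p_3$ of the hermitian forms on $(S_2^*)_Z$. The elements $\sqrt d\,p_0^{-1}p_i$ ($i=1,2,3$) generate a framed quaternion algebra $Q_3$. Put $D=Q_1\otimes Q_2\otimes Q_3$. Up to a non-zero constant in each term,
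\[ h=h_{x_0}+\sqrt d\,\big(h_{x_1}u_3v_3+h_{x_2}u_3+h_{x_0\wedge x_1\wedge x_2}v_3\big)\in D_Z . \]
When $v$ is invertible, it transports the frame of $\End(S_8)$ to a frame of $(D_Z,\tau_h)$, and $[v]$ is determined by this identification. Thus $\mc X$ is birational to the stack of triples consisting of a framed $D$, an element $h$ up to scalars, and a frame of $(D_Z,\tau_h)$. In these terms \eqref{e.slice} reads
\[ \re h\in\Pi:=k\oplus Q_1^0u_3\oplus Q_2^0v_3. \]

Over $\overline k$, the pair $(v,\bar v)$ is an arbitrary $16\times8$ matrix, and $\re h$ is the pull-back of a symplectic form on $\overline k^{16}$. The matrices of rank $r$ with isotropic image form a set of dimension $r(16-r)-\binom r2+8r\leq100$. By homogeneity, every fiber of $(v,\bar v)\mapsto\re h$ has dimension at most $100=128-28$. The fibers over non-degenerate forms are $\on{Sp}_{16}$-orbits. Hence $Y$ has codimension $21$, and has a single component $Y_0$ of that codimension. The locus in $Y$ where $v$ is invertible is non-empty and has pure codimension $21$, so it is dense in $Y_0$.

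Now forget the orthogonal decomposition of $\phi$, and consider the generic object of $\mc Y=[\mathbf P/(\Gamma_2\times\SO(\phi))]$. Its $10$-dimensional form is anisotropic. By specialization, it suffices to exhibit one object with this property. Take the difference of the pure parts of independent generic $3$-fold and $2$-fold Pfister forms, let $Q_1$ represent its Clifford invariant, and let $Q_2$ be split.

Over the generic object we solve \eqref{e.slice} one vector at a time. There are $9$ linear conditions on $x_0$ in a $10$-dimensional space. There are then $6$ linear conditions on $x_1$ in the $9$-dimensional space $x_0^\perp$, and $6$ on $x_2$ in an $8$-dimensional space. The other vectors need only be orthogonal to their predecessors. At each stage take the generic point of the projective space of solutions. The form stays anisotropic, so we obtain a rational subvariety, of codimension at most $21$, of the variety of orthogonal decompositions. By the previous paragraph, it must be dense in the generic fiber of $[Y_0/(\Gamma_2\times\Gamma')]\to\mc Y$. By (R1), imposing the condition $\re h\in\Pi$ does not change the stable birational class of $\mc X$.

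Finally, $Q_1^0u_3\oplus Q_2^0v_3$ has a basis of six symmetric, pairwise anticommuting generators of $D$. Thus $D$ is the even Clifford algebra of the $7$-dimensional space $\Pi$, with the quadratic form $a+z\mapsto a^2-z^2$. The group $\SO(\Pi)\subset\on{PGL}_1(D)$ acts on the involutions $\tau_h$. It preserves the condition $\re h\in\Pi$, and moves the line spanned by $\re h$ through its vector representation. Its diagonal subgroup is $\Gamma_3$. So the stacks defined by $\re h\in\Pi$ and by $\re h\in k^\times$ both fiber over the quotient by $\SO(\Pi)$. The generic fibers consist of all orthogonal decompositions of the twisted space $\Pi$, and of those that begin with the line spanned by $\re h$. Both are rational. This proves that $\mc X\sim\mc X_1$.

\subsection*{Step 2: Adapting the frames}
For general $x$, the algebra $L=F[x^2]$ is quartic and its centralizer in $D$ is a quaternion algebra over $L$. It is symmetric for both $\omega$ and $\tau_h$. For the generic $(D,\omega,x)$ its Galois group is the image $\on S_4$ of the Weyl group of type $C_4$, and this persists under regular extensions. We apply Proposition~\ref{moving} and (R1), first to the frame of $(D,\omega)$ and then to the frame of $(D_Z,\tau_h)$. So we may assume that both are adapted to $L$.

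The first frame now gives $D=Q\otimes A$, where $Q$ is a quaternion algebra, $A$ is framed of degree $4$, $L\subset\Sym(A,\omega)$, and $x$ is a general element of $Q^0\otimes L$. We forget the frame of $Q$.

In the second frame, choose a generator $u_1$ of the first line and put $j=\sqrt d\,u_1$. Then $j\in Q^0\otimes L\otimes Z$ is $\tau_h$-symmetric, and $j^2=e\in F^\times$. Let $E=F(\sqrt e)\simeq F[j]$, and let $\mc A_j$ be the centralizer of $j$ in $D_Z$. With $\tau_h$, this is a unitary algebra of degree $4$ over $E$. The last four lines of the frame define a framed $F$-form of $\mc A_j$ with center $Z$. Given these, $Fv_1$ ranges over an open subset of a projective line, and we forget it.

Under $A_3=D_3$, the group $\Gamma_2$ is the quotient of the diagonal subgroup of $\SO_6$ by its direct factor $\{\pm1\}$. So by (R1) we may replace the framed $F$-form by a $6$-dimensional quadratic form $\psi_0$ over $F$ with discriminant algebra $Z$, together with an isomorphism
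\begin{equation}\label{e.psi}
C_0(\psi_0)\otimes E\simeq(\mc A_j,\tau_h)
\end{equation}
of $E\otimes Z$-algebras with involution. Thus $\mc X\sim\mc X_2$, the stack of tuples $(L,Q,A,x,j,\psi_0)$ with an isomorphism \eqref{e.psi}.

\subsection*{Step 3: Eliminating $x$ and $j$}
First, we may replace $1+\sqrt d\,x$ by a general element $h\in\Sym(Q_Z,*)\otimes L$. Indeed, for such $h$ the map $r\mapsto\on{Trd}(rh)$ is an isomorphism $\Sym(Q_Z,*)\to L$. Let $r$ be the preimage of $2$; it is invertible. The unitary involution $a\mapsto ra^*r^{-1}$ comes from a unique $F$-form $Q'$ of $Q_Z$, and $rh=1+\sqrt d\,x'$ with $x'\in Q'^0\otimes L$. The pairs $(Q,h)$ and $(Q',rh)$ define the same involution of $D_Z$. Conversely, $(Q,h)$ is recovered from $(Q',x',r)$, where $r$ is a general symmetric element of $Q'_Z$. So the new stack is birational to a vector bundle over $\mc X_2$.

Next, put $\varepsilon=\frac12(1+j/\sqrt e)\in D_Z\otimes E$. The right module $\mc M=\varepsilon(D_Z\otimes E)$ carries the hermitian form $\ang{y,y'}=y^*hy'$. Its endomorphism algebra, with the adjoint involution, is $(\mc A_j,\tau_h)$. In particular $L$ acts on $\mc M$ on the left by self-adjoint operators. The generator $g=\varepsilon$ lies in the vector space
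\[ \mc M^L=\{g\in\mc M:\ \ell g=g\ell\text{ for all }\ell\in L\}. \]

This construction can be reversed. Let $\mc M$ be a hermitian $D_Z\otimes E$-module whose endomorphism algebra has degree $4$ and contains $L\otimes E$ among its symmetric elements. Let $g\in\mc M^L$ be general. Then $g$ generates $\mc M$. The element $p=\ang{g,g}$ commutes with $L$, so it lies in $\Sym(Q_Z,*)\otimes L\otimes E$, and it has rank $1$ in each geometric factor. Let $p'$ be its conjugate over $F$, and put
\[ h=p+p',\qquad j=\sqrt e\,h^{-1}(p-p'). \]
Then $h^{-1}p$ is an idempotent with the same right annihilator as $g$, so the two constructions are mutually inverse.

By (R1) we may forget $g$. We may also forget the hermitian form, which is determined by its adjoint involution up to $E^\times$. What remains of $\mc M$ is a Morita equivalence between $C_0(\psi_0)\otimes E$ and $D_Z\otimes E$. Hence $\mc X\sim\mc X_3$, where the objects of $\mc X_3$ consist of
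\begin{itemize}
\item $L$, $Q$, $e$, and a framed $A$ with $L\subset\Sym(A,\omega)$;
\item a form $\psi_0$ as above, with an embedding of $L\otimes E$ in the symmetric elements of $C_0(\psi_0)\otimes E$;
\item a point of $\SB([C_0(\psi_0)]+[Q]+[A])$ over $E\otimes Z$.
\end{itemize}

\subsection*{Step 4: Parametrizing $\mc X_3$}
Let $C$, $\delta$ and $f$ be attached to the generic $L$ as in Lemma~\ref{tori}(b). Then $C$ is a field, and it remains a field over all the function fields below. Let $s\colon E\to F$ be a non-zero linear form with $s(1)=0$. To give $\psi_0$ is to give the form $\psi=\psi_0\otimes E$ and a general Lagrangian $\Lambda$ of $s_*\psi$. The Lagrangian must lie in a prescribed family, since the two families yield the discriminants $d$ and $de$.

By Lemma~\ref{tori} we may parametrize $A$ by $b\in C^\times$, and $\psi=\psi_{d,w}$ by $w\in(C\otimes E)^\times$. Adding a redundant variable, write
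\[ w=zby,\qquad z\in E^\times,\quad y\in(C\otimes E)^\times. \]
Over $E\otimes Z$ we have $\psi_{d,w}\simeq\psi_{1,w}$. Since $N_{C/F}(\delta)$ is a square, the class $[C_0(\psi)]+[Q]+[A]$ equals $\cores(\delta,y)+[Q]$, where the corestriction is along $C/F$. Apply Lemma~\ref{weil} over $E$. It allows us to replace the point of the Severi--Brauer variety by an element $t\in E^\times$ and an $E$-point $\xi$ of
\begin{equation}\label{e.sb}
\SB\big(\cores(\delta,y)+[Q]+(d,t)\big).
\end{equation}
So $\mc X_3$ is stably birational to a fibration over the stack $\mc V$ of tuples $(L,Q,e,t,y,\xi)$, whose fibers consist of the triples $(z,b,\Lambda)$.

\smallskip
\emph{The generic fiber is stably rational.} Let $\Theta$ be the quaternion algebra $(d\delta,N_{E/F}(zy))$ over $C$. Transferring first along $E/F$ gives
\[ s_*\psi=f_*\big(b\,s(zy)\,n_\Theta\big). \]
The class in \eqref{e.sb} vanishes over $\mc V$, so the projection formula gives
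\begin{align*}
\cores_{C/F}[\Theta]&=\cores_{E/F}\big((d,zN_{C/F}(y))+[Q]+(d,t)\big)\\
&=\big(d,N_{E/F}(z')\big),\qquad\text{where } z'=z\,t\,N_{C/F}(y).
\end{align*}
This class is the Clifford invariant of $s_*\psi$, so it vanishes in the presence of $\Lambda$. We may therefore add to the data an element $z''\in Z$ with $N_{Z/F}(z'')=N_{E/F}(z')$. The pairs $(z',z'')$ form the cone over an isotropic quadric surface, which is rational. Over its function field $\Theta$ has trivial corestriction, so the pairs $(b,\Lambda)$ form a stably rational variety by Lemma~\ref{transfer}. Hence $\mc X\sim\mc V$.

\smallskip
\emph{The base is stably rational.} The triples $(Q,e,t)$ form a stably rational stack. Fix the generic one, and put $A'=Q_E\otimes_E(d,t)$. By Lemma~\ref{tori} with $d=1$, we may replace $y$ by an Albert form over $E$ with an embedding of $L\otimes E$ in its biquaternion algebra $A''$. We may replace $\xi$ by an isomorphism $A''\simeq A'$. The Albert forms of $A'$ form a neutral $\mu_2$-gerbe, so we may then forget the Albert form. What is left is the variety of quartic $F$-subalgebras $L\subset A'$ considered in Lemma~\ref{pencil}. It is stably rational, because $\cores_{E/F}[A']=(d,N_{E/F}(t))$ has index at most $2$. This completes the proof of Proposition~\ref{prop.14}. \qed

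\begin{proof}[Proof of Theorem~\ref{mainthm}(a)]
By part (b) we may assume that $\dim_kS=128$. There are two cases.

In the first, $n=14$, the discriminant $d$ is non-trivial, and $k(\sqrt d)$ splits $c(q)$. Then $c(q)=(d,t_0)$ for some $t_0\in k^\times$. By Lemmas~\ref{reduction} and~\ref{weil}, $B\Spin(q)\sim\mc X$, which is stably rational by Proposition~\ref{prop.14}.

In the second, $c(q)=0$, and either $n=15$, or $n=16$ and the discriminant is trivial. Then $B\Spin(q)\sim X_7(0)$. By Lemma~\ref{weil}, the generic fiber of the function $a_7$ on $X_7(0)$ is stably birational to the stack $\mc X$ attached to the extension $k(\sqrt{a_7})/k(a_7)$. Proposition~\ref{prop.14}, applied over $k(a_7)$, finishes the proof.
\end{proof}

\end{document}
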